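\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{Thomassen's conjecture on long directed cycles holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of Dirac says that a $2$-connected graph of minimum degree $k$ is Hamiltonian or has a cycle of length at least $2k$. In 1981, Thomassen conjectured that the same holds for every digraph with all in- and out-degrees at least $k$ in which any two vertices lie on a common cycle. We prove this with $2k$ replaced by $(2-o(1))k$, with no restriction on the number of vertices or on the maximum degree.

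The main step is a structural result. If such a digraph has no cycle of length $2k$, then after deleting few vertices we can find a strongly connected piece in which $O(k)$ vertices meet all long paths.
\end{abstract}

\section{Introduction}

One of the oldest results in extremal graph theory is Dirac's theorem \cite{Dirac} that a $2$-connected graph on $n$ vertices with minimum degree $k$ has a cycle of length at least $\min\{n,2k\}$. This paper concerns its directed analogue, proposed by Thomassen \cite{Th81} in 1981 (see also the survey of Bermond and Thomassen \cite{BT}). The \emph{minimum semi-degree} of a digraph is the smallest of all its in- and out-degrees.

\begin{conj}[Thomassen, 1981]\label{conj}
Let $D$ be a digraph with minimum semi-degree at least $k$ in which any two vertices lie on a common directed cycle. Then $D$ has a Hamilton cycle or a directed cycle of length at least $2k$.
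\end{conj}

A graph is $2$-connected exactly when any two of its vertices lie on a cycle, so the conjecture generalises Dirac's theorem. The bound $2k$ is attained by complete bipartite graphs with a part of size $k$, with every edge directed both ways. As Thomassen observed, strong $2$-connectivity is not a sufficient hypothesis. For example, take two disjoint complete digraphs on $k+1$ vertices, choose $a,a'$ in the first and $b,b'$ in the second, and add the arcs $ab$, $ba'$, $a'b'$, $b'a$. The result is strongly $2$-connected, but its longest cycle has length $k+2$.

Previous work deals with the case where $n$ is close to $2k$, or with paths. Ghouila-Houri \cite{GH} showed that minimum semi-degree $n/2$ forces a Hamilton cycle, which is the case $n\le 2k$. Thomassen \cite{Th81} studied the non-Hamiltonian digraphs with $n=2k+1$. For regular digraphs with $n\le(3-o(1))k$, Lo, Patel and Y{\i}ld{\i}z \cite{LPY} obtained a Hamilton cycle under a related connectivity condition. Bermond, Germa, Heydemann and Sotteau \cite{BGHS} proved that a strongly connected digraph with minimum semi-degree $k$ has a \emph{path} of length $\min\{n-1,2k\}$. Jackson \cite{Jackson} found a path of length $2k$ in every oriented graph with minimum semi-degree $k$. Thomass\'e's conjecture that minimum out-degree $k$ is enough for this was recently proved asymptotically by Ren, Xue and Yang \cite{RXY}, and then in full by Cheng and Folz \cite{CF}.

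These results on paths give no way to close a long path into a cycle. The difficulty is that a path back to the start may have to cross the long path, and high connectivity does not prevent this: no amount of strong connectivity guarantees even a cycle through two given vertices \cite{Th91}. We are not aware of any earlier bound of the form $(1+c)k$, with $c>0$, for Conjecture~\ref{conj} in general. Our main result determines the right constant.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $k_0$ such that the following holds for all $k\ge k_0$. Let $D$ be a digraph with minimum semi-degree at least $k$ in which any two vertices lie on a common directed cycle. Then $D$ has a Hamilton cycle or a directed cycle of length at least $(2-\eps)k$.
\end{theorem}

Thus Conjecture~\ref{conj} holds asymptotically. We do not prove the exact bound $2k$.

Let us describe the proof, assuming that $D$ has no cycle of length $2k$. Call a strongly connected set \emph{focused} if, whenever few of its vertices are deleted, what remains has only one terminal strong component. If $D$ has a small vertex cut, we find two disjoint focused sets, each with few out-neighbours or few in-neighbours. If it has none, then $V(D)$ itself is focused. We then show that, after deleting few vertices from a focused set, $O(k)$ vertices meet all long paths in its terminal component. This is similar in spirit to Pokrovskiy's hyperstability theorem \cite{Pok} for undirected graphs. It allows us to lengthen any cycle through a suitable vertex of the set so that it has about $k$ vertices there. Doing this in two disjoint sets gives the theorem when there is a small cut. When there is none, we cover about $2k$ vertices by two paths and join them through a random set of reserved vertices.

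Several of our tools have a history. Choosing a terminal component for every small set of deleted vertices gives a haven in the sense of Johnson, Robertson, Seymour and Thomas \cite{JRST}. The use of minimal sets with few out-neighbours goes back to Mader \cite{Mader}. Joining a bounded number of long paths through a random reservoir is a standard technique, used for instance by Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan \cite{BFMPY} for rainbow paths. Like Ren, Xue and Yang \cite{RXY}, we restrict to polynomially many relevant vertices before sampling.

\textbf{Organisation.} Section~\ref{sec:prelim} contains notation and the basic properties of focused sets. In Section~\ref{sec:find} we find such sets, and in Section~\ref{sec:cover} we cover their long paths. Section~\ref{sec:lengthen} proves the lengthening lemma, and Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:conc} lists some open problems.

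\section{Notation and preliminaries}\label{sec:prelim}

\textbf{Notation.} Digraphs have no loops or parallel arcs, but may have $2$-cycles. Paths and cycles are directed and are identified with their vertex sets, so $|P|$ is the number of vertices of $P$. A set $A$ \emph{sees} a vertex $v$ if $v$ has an in-neighbour in $A$. We write $\partial^+A$ for the set of vertices outside $A$ seen by $A$, and $\partial^-A$ for the set of vertices outside $A$ with an out-neighbour in $A$.

A \emph{region} is a non-empty set inducing a strongly connected digraph. A \emph{sink} of a set $A$ is a strong component of $D[A]$ which sends no arc to the rest of $A$. By taking a sink, we see that every non-empty set $A$ contains a region $A'$ with $\partial^+A'\subseteq\partial^+A$. The same holds for $\partial^-$. We write $x\ll y$ if $x$ is sufficiently small compared to $y$, and we ignore rounding where it does not matter.

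\textbf{Standing assumptions.} We fix $\eps\in(0,1/100)$, take $k$ sufficiently large, and put $b:=\eps k$. A \emph{constant} is a positive number depending only on $\eps$. Throughout, $D$ is a digraph with minimum semi-degree at least $k$ in which any two vertices lie on a common cycle, and
\begin{equation}\label{eq:short}
\text{every cycle of $D$ has fewer than $2k$ vertices.}
\end{equation}
These assumptions are preserved by reversing all arcs.

We use Menger's theorem in the following form: the maximum number of disjoint paths from $A$ to $B$ equals the minimum size of a set meeting all paths from $A$ to $B$. To find paths ending in distinct members of a family of sets, we apply it after adding one new target vertex for each member. We also use Chernoff's inequality and the following standard consequence of Szemer\'edi's regularity lemma \cite{Sz}.

\begin{lemma}\label{lem:reg}
There is $c>0$ such that every bipartite graph with parts of equal, sufficiently large size $n$ and density at least $1/8$ has the following property. Its parts have subsets $A,B$ of equal size $m\ge cn$ such that the density between any $A'\subseteq A$ and $B'\subseteq B$ with $|A'|,|B'|\ge m/1000$ is at least $0.099$.
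\end{lemma}

\begin{defn}
A region $Q$ is \emph{$s$-focused} if $s+|\partial^+Q|\le k/2$ and, for every $X\subseteq Q$ with $|X|\le s$, the set $Q\sm X$ has exactly one sink. We denote this sink by $T(X)$, and say that $X$ \emph{hides} a set $A$ if $T(X)\cap A=\emptyset$.
\end{defn}

Whenever we write $T(X)$, the set $X$ has size at most $s$. Every non-empty $A\subseteq Q\sm X$ with $\partial^+A\cap Q\subseteq X$ contains $T(X)$. We will use the following consequences of the definition without comment.
\begin{itemize}
\item If $X\subseteq X'$, then $T(X')\subseteq T(X)$. The region $T(X)$ is $(s-|X|)$-focused.
\item Every vertex of $Q$, even one in $X$, starts a path to $T(X)$ whose other vertices lie in $Q\sm X$.
\item A path in $Q$ which starts in $T(X)$ and avoids $X$ stays in $T(X)$.
\end{itemize}
The \emph{rank} $r_X(A)$ is the smallest size of a set $\Gamma$ such that $X\cup\Gamma$ hides $A$, or $\infty$ if there is no such set. We write $r=r_\emptyset$. A single vertex has rank at most $1$, and $r_X(A\cup A')\le r_X(A)+r_X(A')$ as long as this sum is at most $s-|X|$.

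\begin{lemma}\label{lem:access}
Let $\Gamma$ be a smallest set such that $X\cup\Gamma$ hides $A$.
\begin{enumerate}[label=(\alph*)]
\item There are $|\Gamma|$ disjoint paths from $\Gamma$ to $A$ inside $T(X)\sm T(X\cup\Gamma)$.
\item For every $X'$, the set $T(X\cup\Gamma\cup X')$ sees all but at most $|X'|$ vertices of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $|\Gamma|$ vertices of $T(X\cup\Gamma)$. If $|X'|<|\Gamma|$, then one of them lies outside $X'$, and it reaches $T(X\cup X')$, which meets $A$. So by Menger's theorem they are joined to $A$ by $|\Gamma|$ disjoint paths in $T(X)$. Each path meets $\Gamma$, and hence does so exactly once. It cannot return to $T(X\cup\Gamma)$ afterwards, since it could not leave again.

(b) Let $\Gamma'$ be the set of vertices of $\Gamma$ seen by $T(X\cup\Gamma\cup X')$. This region is also the sink $T(X\cup\Gamma'\cup X')$, so $X\cup\Gamma'\cup X'$ hides $A$. Hence $|\Gamma'|+|X'|\ge|\Gamma|$.
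\end{proof}

\begin{lemma}\label{lem:linked}
If $2m\le s$ and $r(F)\ge m$, then there is a set $F'\subseteq F$ of size $m$ such that $|F'\sm T(X)|\le2|X|$ whenever $|X|\le m$.
\end{lemma}

\begin{proof}
Choose $B$ with $|B|\le m$ so that $T(B)$ is as small as possible. Given $X$, let $X':=X\cup(B\cap T(X))$. The non-empty set $T(X)\cap T(B)$ avoids $X'$ and has all its out-neighbours in $Q$ inside itself or $X'$. So $T(X')\subseteq T(B)$. If $|X'|<m$, then adding a vertex of $T(X')$ to $X'$ contradicts the choice of $B$. Hence $|X|+|B\cap T(X)|\ge m$, which gives $|B|=m$ and $|B\sm T(X)|\le|X|$.

As in Lemma~\ref{lem:access}(a), there are $m$ disjoint paths from $B$ to $F$ in $Q$. Let $F'$ be the set of their last vertices. All but $2|X|$ of the paths start in $T(X)$ and avoid $X$, and these end in $T(X)$.
\end{proof}

\section{Finding focused regions}\label{sec:find}

In this section we find focused regions with one further property, which lets us close certain paths into cycles. For a region $G$ and sets $A,X\subseteq G$, let $R(A,X)$ be the set of vertices reachable from $A$ by a path in $G$ whose vertices, except possibly the first, avoid $X$.

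\begin{defn}\label{def:good}
A region $G$ is \emph{$\delta$-good} if it is $\delta k$-focused, $|\partial^+G|\le3b$, and the following holds. Suppose that $P_1P_2$ is a path in $G$ with last vertex $u$, and that $X\subseteq G$ satisfies
\[|X|\le\delta k,\qquad u\in X,\qquad P_1\not\subseteq X,\qquad R(P_2,X)\cap P_1=\emptyset,\qquad R(u,X)\cap P_2=\{u\}.\]
Then some cycle of $D$ contains $P_2$.
\end{defn}

\begin{lemma}\label{lem:find}
There is a constant $\delta$ with the following property. Let $C_0$ be a region, and suppose that some region $A$ disjoint from $C_0$ has $|\partial^+A|\le b$ or $|\partial^-A|\le b$. Then some region disjoint from $C_0$ is $\delta$-good in $D$ or in the reverse of $D$.
\end{lemma}

The lemma follows by applying Lemmas~\ref{lem:H}, \ref{lem:focus} and~\ref{lem:return} in turn, reversing all arcs if necessary before the last one.

\subsection{A minimal component}

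Call a region $A$ \emph{$t$-cut} if $|\partial^+A|\le t$ or $|\partial^-A|\le t$. Put $M_0:=\lceil4/\eps\rceil$.

\begin{lemma}\label{lem:H}
In the setting of Lemma~\ref{lem:find}, there is a region $H$ disjoint from $C_0$ such that
\begin{enumerate}[label=\textbf{H\arabic*}]
\item\label{H1} $H$ contains a $b$-cut region;
\item\label{H2} $H$ contains at most $M_0$ disjoint $(b/2)$-cut regions;
\item\label{H3} every vertex of $\partial^+H$ reaches every vertex of $\partial^-H$ in $D-H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs $(C,H)$ where $C\supseteq C_0$ is a region and $H$ is a strong component of $D-C$ satisfying \ref{H1}. Choose one with $|H|$ minimum. Since $H$ is a strong component of $D-C$, every vertex of $\partial^+H$ reaches $C$ in $D-H$, and every vertex of $\partial^-H$ is reached from $C$ in $D-H$. This gives \ref{H3}.

Suppose that \ref{H2} fails, and take a cycle $C'$ which meets both $C$ and $H$. By \eqref{eq:short}, some $(b/2)$-cut region $A\subseteq H$ has at most $b/2$ vertices on $C'$. As $|A|\ge k-b/2$, the set $A\sm C'$ is non-empty, so it contains a $b$-cut region. This region lies in a strong component of $D-(C\cup C')$ smaller than $H$, a contradiction.
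\end{proof}

\subsection{Repeated branching forces a long cycle}

If no region is focused, then we can split regions in two again and again. The next proof shows that the resulting tree of regions contains a long cycle.

\begin{lemma}\label{lem:focus}
There is a constant $\sigma$ such that every $H$ as in Lemma~\ref{lem:H} contains a region $Q$ which, in $D$ or in its reverse, is $\sigma k$-focused and has $|\partial^+Q|\le2b$.
\end{lemma}

\begin{proof}
Put
\[\ell:=\frac b{100},\quad N_1:=\Big\lceil\frac{2k}\ell\Big\rceil,\quad m:=\frac\ell{N_1+1},\quad N:=\Big\lceil\frac{16k}m\Big\rceil,\quad a:=\frac m{8N+8},\quad L:=\Big\lceil\frac\ell a\Big\rceil,\quad M:=2^L+1,\]
and $s=\sigma k:=m/(8LM)$. Suppose that the lemma fails. Then every region $A\subseteq H$ with $|\partial^+A|\le2b$ has a set of at most $s$ vertices whose deletion leaves two sinks. Applying this $M-1$ times gives the following, and its analogue for $\partial^-$.
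\begin{enumerate}[label=(S)]
\item\label{S} If $A\subseteq H$ is a region with $|\partial^+A|\le3b/2$, then there are a set $X\subseteq A$ with $|X|\le Ms$ and $M$ disjoint regions $A'\subseteq A\sm X$, each with $\partial^+A'\subseteq\partial^+A\cup X$.
\end{enumerate}
Since $M>M_0$, \ref{S} and \ref{H2} show that $H$ has no $(b/4)$-cut region. So every non-empty $A\subseteq H$ has $|\partial^+A|>b/4$ and $|\partial^-A|>b/4$.

By \ref{H1} and symmetry, we may choose an inclusion-minimal region $Q_0\subseteq H$ with $|\partial^+Q_0|\le b$. For a region $A\subseteq Q_0$, let $\nu(A):=|\partial^+A\cap Q_0|$. By minimality, $A$ sees all but at most $\nu(A)$ vertices of $\partial^+Q_0$.

\begin{claim*}[Closing]
Let $\mathcal A$ be a family of regions in $Q_0$, and let $B$ be the set of vertices of $\partial^+Q_0$ not seen by some member of $\mathcal A$. Let $E$ be the set of $e\in Q_0$ such that every member of $\mathcal A$ has a path to $e$ whose interior is non-empty and lies outside $Q_0$. If $B\subseteq X$ and $|X|\le b/4$, then every $t\in Q_0\sm X$ is reached from $E$ by a path in $Q_0\sm X$.
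\end{claim*}

\begin{proof}
The set of vertices which reach $t$ within $H\sm X$ has more than $b/4$ in-neighbours outside itself. So some path from $\partial^-H$ to $t$ avoids $X$ and has all its other vertices in $H$. Let $e$ be the first vertex of its final segment in $Q_0$. We check that $e\in E$.

If the path meets $\partial^+Q_0$, then its last vertex there is seen by every member of $\mathcal A$, and between this vertex and $e$ the path avoids $Q_0$. So $e\in E$. Otherwise, the path avoids $Q_0$ before $e$. By the symmetric argument, each $A\in\mathcal A$ has a path to $\partial^+H$ avoiding $B$. The vertex following its last vertex in $Q_0$ lies in $\partial^+Q_0\sm B$, so it is seen by $A$. Thus $A$ reaches $\partial^+H$ without re-entering $Q_0$, and \ref{H3} completes the route to $e$. (As usual, a walk may be shortened to a path, or to a cycle if its ends coincide.)
\end{proof}

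Let $A\subseteq Q_0$ be a region and $e\in A$. Call $(A,e)$ \emph{soft} if $A$ contains a path $P$ starting at $e$ with $|P|\ge\ell$, and a region $A'\subseteq A\sm P$ which contains an out-neighbour of the last vertex of $P$ and has $|\partial^+A'\cap A|\le m$.

\begin{claim*}[A pair which is not soft]
Some pair $(A,e)$ with $\nu(A)\le\ell$ is not soft.
\end{claim*}

\begin{proof}
Suppose not. Starting from $Q_0$, we obtain regions $Q_0=A_0\supseteq A_1\supseteq\dots\supseteq A_{N_1+1}$ with $\nu(A_i)\le im$, and a path $P_1\cdots P_{N_1+1}$ leading into $A_{N_1+1}$, where $P_i\subseteq A_{i-1}\sm A_i$ and $|P_i|\ge\ell$. Apply the closing claim with $\mathcal A=\{A_{N_1+1}\}$, $X=B\cup(\partial^+A_1\cap Q_0)$ and any $t\in P_1\sm X$. The resulting path from some $e\in E$ to $t$ avoids $A_1$, since it could not leave $A_1$. Follow it until it first meets $P_1$, continue along $P_1\cdots P_{N_1+1}$ into $A_{N_1+1}$, and return to $e$ outside $Q_0$. This cycle has at least $N_1\ell\ge2k$ vertices, contradicting \eqref{eq:short}.
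\end{proof}

\textit{\textbf{The tree of regions.}} Fix such a pair $(A,e)$. We build an $M$-ary tree of depth $L$. Each node $v$ has a region $A_v$ and an entry vertex in $A_v$, and the root has $A$ and $e$.

At a node $v$ of depth less than $L$, greedily choose a path $Y_v$ with $a$ vertices in $A_v$, starting at the entry vertex. We call $Y_v$ the \emph{block} of $v$. Take a sink of $A_v\sm Y_v$ which is reachable within $A_v\sm Y_v$ from an out-neighbour of the last vertex of $Y_v$. Apply \ref{S} to this sink. We get a set $X_v$, the \emph{cut} of $v$, and $M$ regions, which we assign to the children of $v$. For each child, choose a shortest path from the last vertex of $Y_v$ to its region, with all other vertices in $A_v\sm Y_v$. The last vertex of this path is the child's entry vertex. Of any two children, the \emph{nearer} one has a path which avoids the region of the other.

For every node $v$, the set $\partial^+A_v\cap A$ lies in the union of the blocks and cuts of the proper ancestors of $v$. Hence $\nu(A_v)\le3\ell$, and \ref{S} was always applicable. The cuts along any branch have total size at most $m/8$. For a leaf $\lambda$, the blocks and connecting paths along its branch form a path $W_\lambda$ which starts at $e$, has at least $\ell$ vertices, and stops just before the entry vertex of $\lambda$. As $(A,e)$ is not soft, $A_\lambda$ sees at least $7m/8$ vertices in the blocks of its branch.

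Colour each leaf $\lambda$ by the set of depths at which $A_\lambda$ sees the block of its branch. There are fewer than $M$ colours. Working upwards from the leaves, we find a complete binary subtree of depth $L$ whose leaves all have the same colour. The last $\lceil m/(2a)\rceil$ blocks of a branch have at most $m/2+a$ vertices in total. So the common colour contains at least $m/(8a)=N+1$ earlier depths, say $i_0<\dots<i_N$.

We prune the binary subtree as follows. Nodes at depths $i_0,\dots,i_N$ are called \emph{forks} and keep both children. Other nodes of depth less than $L-1$ keep one child. At depth $L-1$, we call the nearer child $\lambda$ a \emph{terminal} and the other child $\lambda'$ its \emph{twin}. There are $2^{N+1}$ terminals. Let $D_\lambda$ be the region of the child of the last fork on the branch to $\lambda$. These regions are disjoint, and $D_\lambda$ contains the last $m/2$ vertices of $W_\lambda$.

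For each terminal $\lambda$, choose a vertex $t$ of $W_\lambda$, outside the cuts of its branch, which starts a final segment of $W_\lambda$ with between $m/4$ and $m/2$ vertices. There are two cases.
\begin{enumerate}[label=(\roman*)]
\item If $A_\lambda$ does not see $t$, put $t_\lambda:=t$.
\item Otherwise $t$ lies in a block. The twin has the same colour as $\lambda$, so $A_{\lambda'}$ sees a vertex $t_\lambda$ of this block.
\end{enumerate}
The \emph{tail} of $\lambda$ is the final segment of $W_\lambda$ starting at $t_\lambda$. It lies in $D_\lambda$, avoids $A_{\lambda'}$, and has between $m/8$ and $m$ vertices.

Let $\mathcal A$ consist of the regions of the two children of the top fork, and define $B$ and $E$ as in the closing claim, so $|B|\le6\ell$. Let $X^*$ consist of $\partial^+A\cap Q_0$ and the blocks and cuts of all forks and their ancestors. A path in $Q_0\sm X^*$ cannot leave the region of a fork or of a child of a fork.

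\begin{claim*}[Rails]
There are disjoint paths $R_\lambda\subseteq Q_0\sm X^*$ from $E$ to $t_\lambda$, one for each terminal $\lambda$, which avoid the regions of all terminals and meet the tails only in their last vertices.
\end{claim*}

\begin{proof}
By Menger's theorem, it is enough to find one such path avoiding a given set $X'$ of fewer than $2^{N+1}$ vertices. Choose $\lambda$ with $D_\lambda\cap X'=\emptyset$. Let $X''$ be the union of $X'$, $B$, $\partial^+A\cap Q_0$, the tail of $\lambda$, and the blocks and cuts on the branch to $\lambda$. Then $|X''|\le b/4$. In case (i), apply the closing claim to $X''\sm\{t_\lambda\}$ and $t_\lambda$. In case (ii), apply it to $X''$ and an in-neighbour of $t_\lambda$ in $A_{\lambda'}$, and then add the arc to $t_\lambda$.

In either case the path cannot enter $A_\lambda$, as it could not leave. For the same reason, at each fork above $\lambda$ it cannot enter the region of the child which does not lead to $\lambda$. Everything else that it has to avoid lies in such regions.
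\end{proof}

\textit{\textbf{Building the cycle.}} Let $v$ be a fork, and let $\lambda$ be the terminal reached from $v$ by always taking the nearer child. Follow $W_\lambda$ from the end of $Y_v$ until it first meets a rail $R_\mu$. This happens at $t_\lambda$ at the latest, and $\mu$ lies below $v$ because $R_\mu$ cannot leave $A_v$. Continue along $R_\mu$ and then along the tail of $\mu$, and step into $A_\mu$. Call this route $\Lambda_v$. Let $\beta(v)$ be the child of $v$ above $\mu$, and let $\alpha(v)$ be the other child.

The route $\Lambda_v$ is a path in $A_v$ which meets $A_\mu$ only in its last vertex. Indeed, if $\mu\ne\lambda$, then $W_\lambda$ avoids $D_\mu$, because it takes the nearer child at the fork where $\lambda$ and $\mu$ separate. Moreover, $\Lambda_v$ avoids $A_{\alpha(v)}$. If $\alpha(v)$ is the farther child, this is because $W_\lambda$ and $R_\mu$ both avoid its region. If $\alpha(v)$ is the nearer child, then $W_\lambda$ met $R_\mu$ before entering $A_{\alpha(v)}$, since $R_\mu$ avoids that region. Finally, $\Lambda_v$ meets no rail other than $R_\mu$.

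Let $v_0$ be the top fork, and let $v_{j+1}$ be the first fork at or below $\alpha(v_j)$. Start along the rail and the tail of any terminal below $\alpha(v_N)$, and step into its region. For $j=N,N-1,\dots,1$, do the following. Move within the current terminal region to an in-neighbour of the block $Y_{v_j}$, which is possible as $i_j$ belongs to the common colour. Then go along the block to its end and follow $\Lambda_{v_j}$. Apart from the first rail, everything used before this step lies in $A_{\alpha(v_j)}$. The first rail avoids $Y_{v_j}$ and $\Lambda_{v_j}$, and it avoids $A_{\beta(v_j)}$. So we still have a path.

Finally, go to $Y_{v_0}$ in the same way, and follow $\Lambda_{v_0}$ until it enters $A_{\beta(v_0)}$. This region is unused and belongs to $\mathcal A$. So from it we can return, outside $Q_0$, to the start of the first rail. The resulting cycle contains $N+1$ tails, and hence at least $(N+1)m/8>2k$ vertices. This contradicts \eqref{eq:short}.
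\end{proof}

\subsection{Closing paths into cycles}

We now shrink a focused region to a good one. By \ref{H2}, there are essentially only boundedly many places from which a returning path could have to come, and we reserve a route to each of them.

\begin{lemma}\label{lem:return}
There is a constant $\delta$ such that, if $H$ is as in Lemma~\ref{lem:H} and $Q\subseteq H$ is $\sigma k$-focused with $|\partial^+Q|\le2b$, then $Q$ contains a $\delta$-good region.
\end{lemma}

\begin{proof}
Choose constants $\sigma_0\ll\sigma_1\ll\dots\ll\sigma_{M_0+1}\ll\sigma,\eps$. Let $\mathcal B_t$ be the family of regions $B\subseteq H$ with $|\partial^-B|\le b/2$ and $r(B\cap Q)\le\sigma_tk$. Take a maximal disjoint subfamily of $\mathcal B_0$, extend it to one of $\mathcal B_1$, and so on. By \ref{H2}, one of these extensions adds nothing. So for some $t\le M_0$ there are $B_1,\dots,B_p\in\mathcal B_t$, with $p\le M_0$, such that every member of $\mathcal B_{t+1}$ meets one of them. Put $B_0:=\partial^+H$. For $0\le i\le p$, choose $a_i\in Q$ which starts a path to $B_i$ with no other vertex in $Q$.

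Choose constants $\sigma_{t+1}\gg g_0\gg\dots\gg g_p\gg\delta$. We build a set $X_0$ in three stages.
\begin{enumerate}
\item Start with a set of size at most $M_0\sigma_tk$ which hides $B_1,\dots,B_p$.
\item For $i=0,\dots,p$, do the following. Starting from $\{a_i\}$, add in-neighbours in $Q$ one at a time until the resulting set $A_i$ has rank $g_ik$ with respect to the current $X_0$. Then add to $X_0$ a smallest set $\Gamma_i$ needed to hide $A_i$.
\item While there is $X$ with $|X|\le\delta k$ such that more than $b/10$ vertices of $\partial^+Q$ are seen by $T(X_0)$ but not by $T(X_0\cup X)$, add $X$ to $X_0$. This happens at most $20$ times.
\end{enumerate}
Then $|X_0|+\delta k\le\sigma_{t+1}k$, and $G:=T(X_0)$ is $\delta k$-focused with $|\partial^+G|\le3b$. There are only boundedly many choices of $t$ and $p$, and a $\delta$-good region is also good for any smaller constant. So we may take $\delta$ to depend on $\eps$ alone.

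Let $P_1,P_2,u,X$ be as in Definition~\ref{def:good}. Put $T:=T(X_0\cup X)$ and $R:=R(P_2,X)$, and fix $q\in P_1\sm X$. We have $T\subseteq R(u,X)\sm\{u\}$. So $T\subseteq R$, the set $T$ avoids $P_2$, and $u$ has a path to $T$ which avoids $P_2\sm\{u\}$. It is therefore enough to find a walk from $T$ to $q$ avoiding $P_2$. We can then stop at the first vertex of $P_1$ that we meet, and obtain a cycle containing $P_2$.

By Lemma~\ref{lem:access}(b), $T$ sees a vertex of each $\Gamma_i$. By Lemma~\ref{lem:access}(a), this vertex has a path to $A_i$ outside $G$. The set $A_i$ avoids $G$, and each of its vertices reaches $a_i$ within $A_i$. Hence $T$ reaches each $B_i$ by a walk avoiding $G\sm T$.

Let $Z$ be the set of vertices of $\partial^+Q$ seen by $G$ but not by $T$, so $|Z|\le b/10$. Let $S$ be the set of vertices which reach $q$ in $D-(X_0\cup X\cup Z)$. Suppose first that $S$ meets $R$, and take a path to $q$ in $S$ with only its first vertex in $R$. Its second vertex must lie in $\partial^+Q\sm Z$ and is seen by $G$. So it is seen by $T$, and we are done.

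Now suppose that $S$ avoids $R$, and hence avoids $P_2$ and $T$. If $S\not\subseteq H$, then $S$ meets $\partial^-H$. In this case we walk from $T$ to $B_0$, then to $S$ using \ref{H3}, and then within $S$ to $q$. If $S\subseteq H$, then $S$ contains a region $B$ with $\partial^-B\subseteq X_0\cup X\cup Z$. As $X_0\cup X$ hides $B$, we have $B\in\mathcal B_{t+1}$, so $B$ meets some $B_i$ with $i\ge1$. We walk from $T$ to $B_i$, then within $B_i$, which avoids $G$, to $B$, and then within $S$ to $q$.
\end{proof}

\section{Covering the long paths of a good region}\label{sec:cover}

Throughout this section, $\delta$ is a constant and $G$ is a $\delta$-good region. We work inside $D[G]$, so that $T$, $r$ and $\partial^+$ all refer to $G$. Every vertex of $G$ has at least $k/2$ out-neighbours in $G$. Our aim is the following lemma.

\begin{lemma}\label{lem:cover}
There are constants $\zeta\le\delta/4$ and $\ell$, and sets $X,Z,K\subseteq G$ with $|X|\le2\zeta k$, $|Z|\le22k$ and $|K|\ge k/8$, such that
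\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} every path with $\ell$ vertices in $T(X)$ meets $Z$;
\item\label{C2} $K\sm X'\subseteq T(X')$ for every $X'$ with $|X'|\le4\zeta k$.
\end{enumerate}
\end{lemma}

We first find a dense spot which cannot be hidden by a small set. We then use it to join many disjoint paths into a single cycle.

\subsection{A dense spot of large rank}

For $Y\subseteq G$, let $F(Y)$ be the set of vertices of $G$ with at least $k/4$ out-neighbours in $Y$.

\begin{lemma}\label{lem:dense}
There are a constant $\gamma\le\delta/2$ and a set $Y\subseteq G$ with $|Y|\le2k$ and $r(F(Y))\ge\gamma k$.
\end{lemma}

\begin{proof}
Put $a:=\delta k/10$, $M:=\lceil2k/a\rceil$ and $N:=M+1$. Let $2\theta:=(\delta/5)^M$ and $M_1:=\lceil N/\theta\rceil$. Choose constant multiples of $k$ with $\gamma k\ll m_1\ll\dots\ll m_N\ll a$, where all ratios are small in terms of $M_1$ and $\theta$. Suppose that the lemma fails.

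Let $W$ be a path in $G$, and let $U$ be a set of out-neighbours of its last vertex outside $W$. We call the set $\Pi$ of vertices reachable from $U$ in $G\sm W$ a \emph{pocket}. By \eqref{eq:short}, $\partial^+\Pi$ lies among the last $2k$ vertices of $W$, so $|\partial^+\Pi|\le2k$. If $U=\{v\}$, then $\Pi\sm\{v\}$ is a pocket for the path $Wv$. If no single vertex of $U$ generates $\Pi$, then $\Pi$ is a union of two smaller pockets. Taking a minimal pocket and using subadditivity, we get the following, for $|X|\le a$ and $\mu\le a$:
\begin{equation}\label{eq:pocket}
\text{every pocket with $r_X\ge\mu$ contains a pocket with $\mu\le r_X\le2\mu$.}
\end{equation}

A \emph{$j$-chain} is a pair $(P,X)$ with the following properties. The set $X$ has fewer than $a$ vertices. The path $P=P_1\cdots P_j$ has $|P_i|\ge a$ for all $i$, and its \emph{tail} $P_j$ has exactly $a$ vertices. Finally,
\[R(P_{i+1}\cup\dots\cup P_j,\,X)\cap(P_1\cup\dots\cup P_i)=\emptyset\qquad\text{for all }1\le i<j.\]
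There is no $N$-chain. Otherwise Definition~\ref{def:good}, applied with the set $X\cup P_N$, would give a cycle containing $P_2\cdots P_N$, and this has at least $2k$ vertices. On the other hand, $G\sm\{v\}$ is a pocket of infinite rank for any vertex $v$. So the following claim gives a contradiction.

\begin{claim*}
Let $1\le j\le N$ and $|X|\le a-2m_j$, and let $\Pi$ be a pocket with $r_X(\Pi)\ge m_j$. Then there is a $j$-chain $(P,X')$ with $X\subseteq X'$ and $|X'|\le|X|+m_j$ whose tail lies in $\Pi\cap T(X)$.
\end{claim*}

We prove the claim by induction on $j$. Let $Y:=\partial^+\Pi$. By assumption, we can add fewer than $\gamma k$ vertices to $X$ to obtain a set $X^0$ which hides $F(Y)$. Every vertex of $\Pi\cap T(X^0)$ then has at least $k/4$ out-neighbours in $\Pi$. The case $j=1$ follows by building a path greedily in $\Pi\cap T(X^0)$.

Now assume the claim for $j$, and suppose that it fails for $j+1$ with $X$ and $\Pi$. Choose constant multiples of $k$ with $m_{j+1}\gg\mu_1\gg\dots\gg\mu_{M_1}\gg m_j$. Call a non-empty set $J\subseteq\Pi$ an \emph{outlet} if $|\partial^+J\sm Y|\le2a$. For $i=1,\dots,M_1$, we find a union of outlets $\mathcal J_i\subseteq T(X^{i-1})$ with
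\begin{equation}\label{eq:outlet}
\mu_i/2\le r_{X^{i-1}}(\mathcal J_i)\le2\mu_i.
\end{equation}
We then put $X^i:=X^{i-1}\cup\Gamma_i$, where $\Gamma_i$ is a smallest set for which this hides $\mathcal J_i$.

\textit{\textbf{Finding the outlets.}} By \eqref{eq:pocket}, there is a pocket $\Pi_i\subseteq\Pi$ with $\mu_i\le r_{X^{i-1}}(\Pi_i)\le2\mu_i$. Choose $\Delta$ with $|\Delta|\le2\mu_i$ such that $T':=T(X^{i-1}\cup\Delta)$ avoids $\Pi_i$. Let $\mathcal J_i$ be the union of all outlets contained in $T(X^{i-1})\sm T'$. The upper bound in \eqref{eq:outlet} is clear.

Suppose that $X^{i-1}\cup\Delta'$ hides $\mathcal J_i$, where $|\Delta'|<\mu_i/2$. By induction, there is a $j$-chain $(P,X'')$ with $X''\supseteq X^{i-1}\cup\Delta'$ whose tail $P_j$ lies in $\Pi_i\cap T(X^{i-1}\cup\Delta')$. Put $X':=X''\cup\Delta$, so that $|X'|\le|X|+m_{j+1}<a$. Let $u$ be the last vertex of $P$. Let $J$ be the set of vertices reachable from $u$ by a path in $\Pi$ whose other vertices avoid $X'\cup P_j$.

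The set $J$ is an outlet. It lies in $T(X^{i-1}\cup\Delta')$, so it is not contained in $\mathcal J_i$, and therefore it meets $T'$. Extend $P$ within $J$ until it first reaches a vertex $w\in T'$. Then continue greedily in $(\Pi\cap T')\sm X'$, so that the part starting at $w$ has $a$ vertices.

All the new vertices lie in $R(u,X'')$, so neither they nor anything reachable from them without meeting $X'$ lies in $P_1\cup\dots\cup P_{j-1}$. Everything reachable from the last part without meeting $X'$ lies in $T'$, which avoids $P_j$ and the new vertices before $w$. Adding these vertices to $P_j$, we obtain a $(j+1)$-chain as in the claim, a contradiction. This proves \eqref{eq:outlet}.

\textit{\textbf{Long paths through the outlets.}} The sets $L_i:=T(X^{i-1})\sm T(X^i)$ are disjoint. By Lemma~\ref{lem:access}(a), each $x\in\Gamma_i$ has a path in $L_i$ to $\mathcal J_i$. Stop this path at its first vertex in $\mathcal J_i$, which lies in an outlet $J\subseteq\mathcal J_i$, and continue greedily in $J$ for $a$ vertices. Let $J'$ be the set of vertices reachable from the last vertex within $J$, avoiding the rest of the path.

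We have $|\partial^+J'|>9a$, as otherwise $T(\partial^+J'\cup X^i)$ would lie in both $J'$ and $T(X^i)$. Also $|\partial^+J'\sm Y|\le3a$. So $J'$ sees a set $E(x)\subseteq Y\sm X^{M_1}$ of at least $5a=\delta k/2$ vertices. For each $y\in E(x)$, we have a path from $x$ to an in-neighbour of $y$ which lies in $L_i$ and has at least $a$ vertices.

A random $M$-element subset $O$ of $Y$ lies in a given $E(x)$ with probability at least $2\theta$. So we can fix $O$ and $M+1$ indices $i$ such that, for each of them, the set $\Gamma_i':=\{x\in\Gamma_i:O\subseteq E(x)\}$ has size at least $\theta|\Gamma_i|$. Let $h$ be the largest of these indices, and let $I$ be the set of the other $M$. The set $L_h$ sees all of $O$, and $O$ avoids $X^{M_1}$. Hence $O\subseteq T(X^{h-1})$, and this region avoids $L_i$ for all $i\in I$.

We claim that there are $M$ disjoint paths from $O$, one to each $\Gamma_i'$ with $i\in I$, which lie in $T(X^{h-1})$ apart from their last vertices. Delete a set $\Delta$ of fewer than $M$ vertices and fewer than $M$ of the target sets. Some vertex of $O\sm\Delta$ reaches $T(X^{h-1}\cup\Delta)$. By Lemma~\ref{lem:access}(b), this region sees all but $M+\sum_{i'>i}2\mu_{i'}$ vertices of $\Gamma_i$. So it sees a vertex of $\Gamma_i'\sm\Delta$ for every $i\in I$, and Menger's theorem gives the paths.

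Continue each of these paths through the corresponding $L_i$ to the first vertex of the next one, in any cyclic order. We get a cycle with at least $Ma\ge2k$ vertices, contradicting \eqref{eq:short}. This proves the claim, and hence the lemma.
\end{proof}

\subsection{Adding longer and longer paths}

We now grow a system of disjoint paths which can all be joined into one cycle. Each round adds paths much longer than all the earlier ones. A round therefore needs few paths to make progress, and these can be attached at the cost of a small part of the existing system.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Take $Y$ from Lemma~\ref{lem:dense}. By Lemma~\ref{lem:linked}, there is $F'\subseteq F(Y)$ of size $m_0:=\gamma k$ with
\begin{equation}\label{eq:F}
|F'\sm T(X')|\le2|X'|\qquad\text{whenever }|X'|\le m_0.
\end{equation}
Let $K$ be the set of vertices of $Y$ with at least $m_0/16$ in-neighbours in $F'$. At least $m_0k/4$ arcs go from $F'$ to $Y$, and at most $m_0k/8$ of them end outside $K$. So $|K|\ge k/8$. By \eqref{eq:F}, \ref{C2} holds as long as $8\zeta<\gamma/16$.

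\textit{\textbf{Rows.}} Consider the bipartite graph of arcs from $F'$ to $Y$, treating these as disjoint sets. It has density at least $1/8$, and so does its restriction to some $m_0$ vertices of $Y$. Lemma~\ref{lem:reg} gives sets $F''\subseteq F'$ and $O\subseteq Y$ of size $m\ge c\gamma k$. Put $\zeta:=c\gamma/2000$.

By \eqref{eq:F} and Menger's theorem, there are $m/2$ disjoint paths from $O$ to $F''$. We call them \emph{rows}, and write $A\to B$ if there is an arc from the last vertex of the row $A$ to the first vertex of the row $B$. Suppose that $m/4$ rows have more than $L_0:=100k/m$ vertices each. After discarding $m/1000$ of them, each of the others points to at least $m/50$ of the others. This gives a cycle through more than $m/50$ of these rows, contradicting \eqref{eq:short}.

So we may keep $m/5$ rows with at most $L_0$ vertices each. After discarding at most $m/500$ more, each remaining row points to at least $m/60$ remaining rows, and is pointed to by at least $m/60$. From now on, only these are called rows.

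An \emph{ear} is a path from the first vertex of a row to the last vertex of a row. Given two rows $A,A'$ and at most $m/100$ forbidden rows, Lemma~\ref{lem:reg} provides distinct allowed rows $B,B'$ with $A\to B\to B'\to A'$. Using such pairs to join consecutive ears, we obtain the following.
\begin{enumerate}[label=(E)]
\item\label{E} Any family of at most $m/1000$ disjoint ears which meets at most $m/200$ rows lies on a single cycle. In particular, it has fewer than $2k$ vertices in total.
\end{enumerate}

\textit{\textbf{The rounds.}} We maintain a system $\mathcal P$ of disjoint ears, initially the family of all rows. Its \emph{mass} is the total size of its members which are not rows. At the start of round $j\ge0$, all members have at most $L_j$ vertices. In this round we put $t:=8L_j$ and $n:=\zeta k/t$, remove $2n$ members and add at most $n$. We will have $L_{j+1}\ge2L_j$, so the values of $n$ sum to at most $\zeta k\le m/2000$. Hence \ref{E} always applies to the members which are not rows, and the mass stays below $2k$. The union $Z$ of the members satisfies $|Z|\le22k$. It contains at least $m/6$ vertices of $F'$, so by \eqref{eq:F} it is not hidden by any $2\zeta k$ vertices.

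Choose a maximal family of at most $n$ disjoint paths $S_i$ in $G\sm Z$, each with $t$ vertices, whose first vertices are seen by distinct members $A_i$ of $\mathcal P$. Suppose first that this family has $n$ paths.

We claim that there are disjoint paths from the last vertices of the $S_i$ to $n$ further distinct members $A_i'$, with interiors avoiding $Z$ and all the $S_i$. Delete fewer than $n$ vertices and members in total. Let $X'$ be the union of these with all the $A_i$ and $S_i$, so that $|X'|\le n(t+2L_j)\le2\zeta k$. The last vertex of some $S_i$ was not deleted. It has a path to $T(X')$ whose other vertices avoid $X'$, and $T(X')$ meets $Z$. Stopping at the first vertex in $Z$, we get a path to an available member. So the claim follows from Menger's theorem.

Now form $n$ disjoint ears. The $i$th consists of an initial segment of $A_i$, then $S_i$, then the path just found, and then a final segment of $A_i'$. Replace all the $A_i$ and $A_i'$ by these ears. By \ref{E}, fewer than $n/2$ of the new ears have more than $L_{j+1}:=4k/n$ vertices, and we discard those. The mass has grown by at least $nt/2-2nL_j=\zeta k/4$.

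\textit{\textbf{The last round.}} As the mass stays below $2k$, within $8/\zeta+1$ rounds the maximal family has fewer than $n$ paths. At this point $t$ is bounded by a constant. Let $X$ be the union of the $S_i$ and the $A_i$, so $|X|\le2\zeta k$. By maximality, every path in $T(X)\sm Z$ whose first vertex is seen by $Z\sm X$ has fewer than $t$ vertices.

Let $P$ be any path in $T(X)\sm Z$. Since $T(X)$ is a region which meets $Z$, there is a path $P'$ in $T(X)\sm Z$ which starts at a vertex seen by $Z\sm X$ and ends at the first vertex of $P$. Then $|P'|<t$. So $P$ splits into fewer than $t$ segments, each of which meets $P'$ exactly in its first vertex. Each segment extends an initial part of $P'$, and so it has fewer than $t$ vertices. Hence $|P|<t^2$, and \ref{C1} holds for a constant $\ell\ge t^2$.
\end{proof}

\section{Lengthening a path inside a good region}\label{sec:lengthen}

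We next show that a good region has a vertex at which every path can be lengthened. In this section $\partial^+$ again refers to $D$.

\begin{lemma}\label{lem:lengthen}
Let $\delta$ be a constant and let $G$ be a $\delta$-good region. There is a vertex $u^*\in G$ with the following property. Let $P$ be a path through $u^*$ whose ends lie outside $G$, where the two ends may coincide. Then $P\cup G$ contains a path with the same ends which has at least $k-9b$ consecutive vertices in $G$.
\end{lemma}

\begin{proof}
Take $\zeta,\ell,X,Z,K$ from Lemma~\ref{lem:cover}. Put $\xi:=\eps/(3\ell)$ and choose $\eta\ll\xi\zeta$. Write $T:=T(X)$ and $T_U:=T(X\cup U)$. We first enlarge $X$ so that, for every $U$ with $|U|\le\eta k$,
\begin{equation}\label{eq:tight}
\text{$T_U$ contains all but $\xi k$ vertices of $Z\cap T$, and sees all but $\xi k$ vertices of $\partial^+T$.}
\end{equation}
Adding to $X$ a set $U$ which violates this decreases $|Z\cap T|+|\partial^+T|\le23k$ by at least $\xi k/2$. So after at most $46/\xi$ additions \eqref{eq:tight} holds, and $|X|\le3\zeta k$. Decreasing $\zeta$ in Lemma~\ref{lem:cover} by taking $\gamma$ smaller, we may assume that $|\partial^+T|\le4b$. We write $T_u$ for $T_{\{u\}}$.

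\begin{claim*}
Let $u\in T$ and $s\in T_u$, and let $U\subseteq T\sm(T_u\cup\{u\})$ have size at most $b$. Then $T\sm U$ contains a path from $u$ to $s$ with at least $k-9b$ vertices.
\end{claim*}

\begin{proof}
Let $L:=\ell\lceil23/\eta\rceil$, and let $z\in Z\cap T_u$. Split the first $L$ distance layers from $z$ in $T_u$ into groups of $\ell$ consecutive layers. Some group contains fewer than $\eta k$ vertices of $Z$. By \ref{C1}, these vertices separate $z$ in $T_u$ from all later layers. The sink obtained by deleting them and $u$ is reachable from $z$, so it lies within distance $L$ of $z$. By \eqref{eq:tight}, $z$ is thus within distance $L$ of all but $\xi k$ vertices of $Z\cap T$, by paths in $T_u$.

By double counting, some $z\in Z\cap T_u$ is also reached within $L$ steps from all but $\xi k$ vertices of $Z\cap T_u$. Let $Z^*$ be the set of vertices of $Z\cap T_u$ within distance $L$ of this $z$ in both directions. Then $|(Z\cap T)\sm Z^*|\le3\xi k\le b$.

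For each vertex of $T$, select $k-4b$ of its out-neighbours in $T$. By \ref{C1}, only $O(k^{\ell+1})$ vertices are reachable from $u$ along selected arcs. Consider those among them with at least $b$ selected out-neighbours in $Z^*$. As $|Z^*|\le22k$, we can greedily choose $O(\log k)$ vertices of $Z^*$ which include an out-neighbour of each of them. These lie in a region $R\subseteq T_u$ of size $O(\log k)\le b$. Let $J$ be a shortest path from $R$ to $s$ in $T_u$.

Grow a path $S$ from $u$ along selected arcs, avoiding $U\cup R\cup J$, for as long as possible. At each step, choose a vertex outside $Z$ if one is available. The last vertex of $S$ has at least $k-6b$ out-neighbours in $S\cup J$. If it has one on $J$, then we move to the earliest such vertex and follow $J$, and we are done.

Otherwise $|S|\ge k-6b$. By \ref{C1}, some vertex $v$ of $S$, in a position between $k-9b$ and $k-8b$, is followed by a vertex of $Z$. If $v$ has an out-neighbour on $J$, we are done again. If not, then at most $(k-8b)+2b$ selected out-neighbours of $v$ lie outside $Z$, as none of them was available. So at least $b$ lie in $Z^*$, and $v$ has an out-neighbour in $R$. Follow $S$ to $v$, pass through $R$ to the first vertex of $J$, and follow $J$.
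\end{proof}

By \ref{C2}, every $y\in K\cap T$ lies in $T_u$ for all $u\in T\sm\{y\}$. Moreover, $|K\cap T|>4b$. For each $x\in\partial^+T$, there is at most one $y\in K\cap T$ such that $T_y$ does not see $x$. Indeed, given two vertices $y,y'\in K\cap T$, one of them, say $y$, has a path in $T$ to an in-neighbour of $x$ which avoids the other. As $y\in T_{y'}$, this path lies in $T_{y'}$. So we can choose $u^*\in K\cap T$ such that $T_{u^*}$ sees all of $\partial^+T$.

Let $P$ be as in the lemma, and let $u$ be its first vertex in $T$. Some vertex of $P$ after $u$ is seen by $T_u$. If $u\ne u^*$, then $u^*\in T_u$ is such a vertex. If $u=u^*$, then so is the first later vertex outside $T$. Let $x$ be the last such vertex of $P$, and let $s\in T_u$ be an in-neighbour of $x$. Then $x\notin T$, since otherwise $x\in T_u$ and the next vertex of $P$ would also be seen by $T_u$.

Let $U$ be the set of vertices of $T$ which come after $x$ on $P$. Then $U$ avoids $T_u\cup\{u\}$. Each maximal segment of $P$ inside $U$ is followed by a vertex of $\partial^+T$ which $T_u$ does not see. By \eqref{eq:tight}, there are at most $\xi k$ such segments, and $|U\cap Z|\le\xi k$. So \ref{C1} gives $|U|\le3\xi\ell k=b$. Now replace the part of $P$ from $u$ up to the predecessor of $x$ by the path given by the claim.
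\end{proof}

\section{Long cycles}\label{sec:final}

It remains to treat digraphs with no small cut, and to put the pieces together. The counting in the next proof is the one used for long paths in \cite{BGHS,GH}.

\begin{lemma}\label{lem:connected}
Suppose that $D$ has more than $2k$ vertices, and that $D-X$ is strongly connected whenever $|X|\le b$. Then $D$ has a cycle with at least $2k-5b$ vertices.
\end{lemma}

\begin{proof}
The region $V(D)$ is $\eps$-good. Indeed, $T(X)=V(D)\sm X$, and the hypotheses on $X$ in Definition~\ref{def:good} can never hold. By Lemma~\ref{lem:cover}, there are a constant $\ell$ and a set $Z$ with $2k\le|Z|\le23k$ which meets every path with $\ell$ vertices.

Any ordered pair of vertices of $Z$ is joined by $b$ internally disjoint paths. At least half of these have $O(1)$ vertices in $Z$, and so have at most $L$ vertices for a constant $L$. For each vertex of $D$, select $k$ out-arcs and $k$ in-arcs. Let $W^+$ be the set of vertices reachable from $Z$ along selected out-arcs, and let $W^-$ be the set of vertices reachable from $Z$ backwards along selected in-arcs. Both sets have size $O(k^{\ell+1})$.

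Put each vertex into a set $V_0$ independently with probability $\eps$, and let $k':=(1-2\eps)k$. By Chernoff's inequality and a union bound, we can fix an outcome with the following properties.
\begin{itemize}
\item Every vertex of $W^+$ has at least $k'$ selected out-neighbours outside $V_0$, and every vertex of $W^-$ has at least $k'$ selected in-neighbours outside $V_0$.
\item $|Z\sm V_0|\ge2k'$.
\item Every ordered pair of vertices of $Z$ is joined by more than $L$ internally disjoint paths, each with at most $L$ vertices and with its interior in $V_0$.
\end{itemize}

Let $C$ be a longest cycle of $D-V_0$. By considering $W^+\sm V_0$, we see that $|C|>k'$. We may assume that $|C|<2k'$, so there is a vertex $v\in Z\sm(V_0\cup C)$. Extend $v$ forwards along selected out-arcs and backwards along selected in-arcs to a maximal path $P$ avoiding $V_0\cup C$. Let $p:=|P|$. We claim that $|C|+p\ge2k'$, which is clear if $p\ge k'$.

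Suppose that $p<k'$. Let $S$ be the set of in-neighbours on $C$ of the first vertex of $P$, and let $S'$ be the set of out-neighbours on $C$ of its last vertex. Both sets have at least $k'-p+1$ elements. Since $C$ is longest, no vertex of $S'$ is among the $p$ vertices following a vertex of $S$ on $C$. As $S'$ is non-empty, this excludes at least $|S|+p-1$ vertices. So $|C|\ge|S|+p-1+|S'|>2k'-p$, as claimed.

If $P$ has fewer than $\ell$ vertices, then $C$ is long enough. Otherwise, open $C$ into a path. Remove fewer than $\ell$ vertices from each end of this path and of $P$, so that all four ends lie in $Z$. Join the two paths into a cycle by two disjoint paths through $V_0$. This cycle has at least $2k'-4\ell\ge2k-5b$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to find a Hamilton cycle or a cycle with at least $2k-18b$ vertices, and then rescale $\eps$. We may assume \eqref{eq:short}. If $D$ has at most $2k$ vertices, then it is Hamiltonian by Ghouila-Houri's theorem \cite{GH}. So by Lemma~\ref{lem:connected}, we may assume that $D-X$ is not strongly connected for some $X$ with $|X|\le b$. A terminal and an initial strong component of $D-X$ are then disjoint regions $A,A'$ with $|\partial^+A|\le b$ and $|\partial^-A'|\le b$.

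Apply Lemma~\ref{lem:find} with $C_0=A'$ and the region $A$. This gives a region $G_1$, disjoint from $A'$, which is $\delta$-good in $D$ or in its reverse. Apply it again with $C_0=G_1$ and the region $A'$ to get such a region $G_2$ disjoint from $G_1$. The conclusion of Lemma~\ref{lem:lengthen} is unchanged by reversing all arcs, so it provides vertices $u_1^*\in G_1$ and $u_2^*\in G_2$.

Take a cycle through $u_1^*$ and $u_2^*$, and regard it as a path from $u_2^*$ to itself. Lemma~\ref{lem:lengthen} for $G_1$ gives a cycle through $u_2^*$ with a segment $S\subseteq G_1$ of at least $k-9b$ vertices. The rest of this cycle is a path through $u_2^*$ from the last vertex of $S$ to its first vertex. Apply Lemma~\ref{lem:lengthen} for $G_2$ to this path. Together with $S$, the new path forms a cycle with at least $2k-18b$ vertices.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

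\textbf{The exact bound.} Conjecture~\ref{conj} remains open, even for large $k$. Our proof chooses its constants through several nested hierarchies and gives no useful estimate for the error term. A natural next step is the following.

\begin{problem}
Show that under the assumptions of Conjecture~\ref{conj} there is a Hamilton cycle or a cycle of length at least $2k-O(1)$.
\end{problem}

\textbf{Cycles through a given vertex.} In a $2$-connected graph of minimum degree $k$, every vertex lies on a cycle of length at least $k+1$. Lemma~\ref{lem:lengthen} is a directed statement of this kind, but our route to it uses the in-degrees and the absence of long cycles elsewhere. It would be interesting to know whether out-degrees alone are enough.

\begin{problem}
Let $D$ be a digraph of minimum out-degree $k$, and let $z$ be a vertex which lies on a common cycle with every other vertex. Must $z$ lie on a cycle of length $k-o(k)$?
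\end{problem}

\end{document}
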